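\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[An unknotting theorem for CMC surfaces]{An unknotting theorem for surfaces of constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Both regions bounded by a properly embedded minimal surface in $\R^3$
have free fundamental group. We prove the same for every properly
embedded surface of constant mean curvature, with no assumption on its
genus, ends or curvature. In particular, a surface of nonzero constant
mean curvature with genus $g$ and $k$ ends closes up at infinity to the
standard Heegaard surface of genus $g+k-1$ in $S^3$. The proof rests on
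a maximum principle for the centers of the largest balls which fit on
one side of the surface, and it works in every dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A basic fact about embedded minimal surfaces is that they are
unknotted. Lawson \cite{La} proved that a closed embedded minimal
surface in $S^3$ bounds a handlebody on each side, so that by
Waldhausen's theorem \cite{Wa} it is determined up to isotopy by its
genus. In $\R^3$, the handlebody structure of the two sides underlies
the topological uniqueness theorems of Meeks--Yau \cite{MY} and
Frohman--Meeks \cite{FM1,FM2}.

These arguments use that both sides of a minimal surface are mean
convex. For example, if a region of $\R^3$ is built up from the sublevel
sets of $|x|^2$, a $2$-handle can only be attached at a point where the
boundary bends strictly away from the region in all directions. Mean
convexity excludes such points (see \cite{Sha,Wu}). A surface of nonzero
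constant mean curvature has just one mean convex side. On the other side
such points do occur, and the surface is not a barrier for the Plateau
problem.

This leaves the question of whether the mean concave side is a
handlebody as well. By Meeks \cite{Me} and Korevaar--Kusner--Solomon
\cite{KKS}, a surface of finite topology with at most three ends is
rotational or has a plane of Alexandrov symmetry, and the answer can be
read off from this. There are many embedded examples with more ends
\cite{Ka,BK} and many of infinite topology, and we know of no earlier
result that covers them. Our aim is to answer the question in general.

We will call an open set $W\subset\R^{n+1}$, $n\ge2$, a \emph{CMC
domain} if

1) $\overline W$ is a smooth manifold with interior $W$ and nonempty
boundary $M$.

2) The mean curvature of $M$, with respect to the normal pointing into
$W$, is constant.

The constant may have either sign or be zero, and neither $W$ nor $M$
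needs to be connected. Each side of a connected, properly embedded
hypersurface of constant mean curvature is a CMC domain. A space is
\emph{dominated} by a complex if its identity map factors through that
complex up to homotopy. Our main result is the following.

\begin{theorem}\label{main}
Let $W\subset\R^{n+1}$ be a CMC domain such that no component of
$\partial W$ is a round sphere. Then $E=\R^{n+1}\setminus\overline W$ is
dominated by a CW complex of dimension at most $n-1$.

In particular, if $M\subset\R^3$ is a connected, properly embedded
surface of constant mean curvature other than a round sphere, then both
components of $\R^3\setminus M$ have the homotopy type of a graph.
\end{theorem}

Thus both sides have free fundamental group, and neither contains a
closed incompressible surface of positive genus. For finite topology we
obtain an analogue of Lawson's theorem. Write $S^3=\R^3\cup\{\infty\}$,
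and let $B_R$ be the closed ball of radius $R$ about the origin.

\begin{theorem}\label{finite}
Let $M\subset\R^3$ be a connected, properly embedded surface of nonzero
constant mean curvature, with finite genus $g$ and $k$ ends,
$1\le k<\infty$. Let $E$ be its mean concave side. For all large $R$,
the surface $\partial(\overline E\cap B_R)$ is a Heegaard surface of
$S^3$ of genus $g+k-1$. Hence its isotopy class depends only on $g+k$.
\end{theorem}

Both theorems fail if the mean curvature is only nearly constant.
Indeed, take a knotted curve which agrees with a straight line outside a
compact set. After scaling, the thin tubes about it have mean curvature
as close to $1$ as we like, while their exteriors have the group of the
knot. We also stress that Theorem~\ref{finite} classifies the closed-up
surface. We do not claim that $g$ and $k$ determine the ambient isotopy
class of $M$ itself.

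To prove Theorem~\ref{main}, we shrink $W$ onto its \emph{medial axis}
$\Sigma$, the set of centers of the maximal open balls in $W$. The
distance to a point may have many local maxima on $\overline W$, but
none of them survives on $\Sigma$.

\begin{theorem}\label{maxprinciple}
Let $W$ be as in Theorem~\ref{main} and let $o\in\R^{n+1}$. Then the
function $|x-o|$ has no local maximum, strict or not, on $\Sigma$.
\end{theorem}

If $W$ is bounded, then $\Sigma$ is compact and nonempty, so
Theorem~\ref{maxprinciple} contains Alexandrov's theorem \cite{Al}. One
step of its proof is Alexandrov's reflection argument. The closest
earlier statement we know is the maximum principle for the Alexandrov
function in \cite{KKS}, which concerns midpoints of chords in one fixed
direction. The computation in Lemma~\ref{focal} is of the kind made for
the inscribed radius in \cite{An,ALM,Br}.

We collect facts about the medial axis in Section~\ref{axis} and prove
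Theorem~\ref{maxprinciple} in Section~\ref{principle}. We then treat
arbitrary topology, and finally the finite topology case.

\section{The medial axis}\label{axis}

Let $W$ be a CMC domain, $M=\partial W$ and
$E=\R^{n+1}\setminus\overline W$. Let $X$ be the position vector of $M$,
$N$ the unit normal pointing into $W$, $S=-dN$ the shape operator, and
$H=\operatorname{tr}S$. We also regard $S$ as a bilinear form. By the
Codazzi equations, $\nabla S$ is a symmetric trilinear form. Since $H$
is constant, $\nabla S$ is trace free and
\begin{equation}\label{laplacians}
\Delta X=HN,\qquad \Delta N=-|S|^2N,\qquad \Delta S=HS^2-|S|^2S.
\end{equation}
The last equation is Simons' identity \cite{Si}.

We will use the \emph{tangency principle}, a consequence of Hopf's
maximum principle. It says that if two hypersurfaces have the same unit
normal at a common interior point, have the same constant mean curvature
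for that choice of normal, and one lies locally on one side of the
other, then they coincide near the point.

Let $d(x)$ be the distance from $x$ to $M$. A \emph{foot} of $x$ is a
point of $M$ at distance $d(x)$ from $x$. For $p\in M$, set
$$r(p)=\sup\{t\ge0 : d(p+tN(p))=t\}\in[0,\infty].$$
So, for finite $t>0$, we have $t\le r(p)$ exactly when the open ball of
radius $t$ centered at $p+tN(p)$ lies in $W$. If $r(p)<\infty$, put
$$c(p)=p+r(p)N(p).$$
The medial axis, or cut locus, is $\Sigma=\{c(p): r(p)<\infty\}$. Note
that if $p$ is a foot of $x\in W$, then $x=p+d(x)N(p)$ and
$d(x)\le r(p)$.

The next lemma is standard (see, for example, \cite{LN}). We include the
proof because $M$ is not compact.

\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}
\item[(a)] If $0<t\le r(p)$ and $t<\infty$, then $I-tS\ge0$ at $p$. If
$0\le t<r(p)$, then $I-tS>0$ at $p$, and $p$ is the only foot of
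$p+tN(p)$.
\item[(b)] If $r(p)<\infty$, then $I-r(p)S$ is singular at $p$, or
$c(p)$ has a foot other than $p$.
\item[(c)] $r$ is a continuous function from $M$ to $(0,\infty]$.
\item[(d)] If $x\in\Sigma$, then $c(p)=x$ for every foot $p$ of $x$.
\item[(e)] $\Sigma$ is contained in $W$ and closed in $\R^{n+1}$, and
$\R^{n+1}\setminus\Sigma$ retracts onto $\overline E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part of (a) holds because $M$ stays outside the ball of radius
$t$ tangent to it at $p$. The second follows by using a slightly larger
tangent ball.

Suppose that $0\le t\le r(p)$, $t<\infty$, that $p$ is the only foot of
$p+tN(p)$, and that $I-tS$ is invertible at $p$. We claim that
$t'\le r(p')$ for all $(p',t')$ near $(p,t)$. If not, there are
$(p_j,t_j)\to(p,t)$ with $t_j>r(p_j)$. Let $q_j$ be a foot of
$p_j+t_jN(p_j)$. Then
$$p_j+t_jN(p_j)=q_j+s_jN(q_j),\qquad |s_j|<t_j.$$
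Since $M$ is properly embedded and the foot in the limit is unique,
$(q_j,s_j)\to(p,t)$. But $(p',t')\mapsto p'+t'N(p')$ is injective near
$(p,t)$ by the inverse function theorem. This proves the claim.

With $t=0$ the claim gives $r>0$, and with $t=r(p)$ it gives (b). With
$t<r(p)$ it shows that $r$ is lower semicontinuous. Upper semicontinuity
follows from the continuity of $d$, so (c) holds.

For (d), write $x=c(q)$, so that $q$ is a foot of $x$. If a foot $p$ had
$d(x)<r(p)$, then $p=q$ by (a), which is absurd.

Since $r>0$, we have $\Sigma\subset W$. If $c(p_j)\to x$, then
$r(p_j)\to d(x)$. So a subsequence of the $p_j$ converges to some
$p\in M$, and $x=c(p)$ by (c). Thus $\Sigma$ is closed. By (a), each
point of $\overline W\setminus\Sigma$ has a unique foot, which therefore
depends continuously on the point. This map and the identity of
$\overline E$ together form the retraction in (e).
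\end{proof}

We also need to know what happens when a maximal ball osculates $M$.

\begin{lemma}\label{osculate}
Suppose $R=r(p)<\infty$, and let $V\subset T_pM$ be the kernel of
$I-RS$.
\begin{enumerate}
\item[(a)] $\nabla S(v,v,v)=0$ for all $v\in V$.
\item[(b)] If $V=T_pM$, then the component of $M$ through $p$ is a round
sphere.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x=c(p)$. Let $v\in V$ be a unit vector, and let $\gamma$ be the
geodesic of $M$ with $\gamma(0)=p$ and $\gamma'(0)=v$. The function
$\phi=\frac12|\gamma-x|^2$ has a minimum at $0$, and
$$\phi''=1+\ip{\gamma-x}{N}\,S(\gamma',\gamma').$$
At $0$, the factor $\ip{\gamma-x}{N}$ equals $-R$ and has derivative
zero. So $\phi''(0)=0$ and $\phi'''(0)=-R\,\nabla S(v,v,v)$. The latter
must then vanish, which proves (a).

If $V=T_pM$, then $H=n/R$. By the tangency principle, the set of feet of
$x$ is open both in $M$ and in the sphere of radius $R$ about $x$. It is
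also closed in both, which proves (b).
\end{proof}

\section{The maximum principle}\label{principle}

In this section we prove Theorem~\ref{maxprinciple}. Suppose that
$|\cdot-o|$ has a local maximum on $\Sigma$ at $x$. If $x=o$, then $x$
is an isolated point of $\Sigma$, and we may replace $o$ by any other
point. So, after a translation, we may assume that $o=0$ and
$\rho=|x|>0$. Put $R=d(x)$. By Lemma~\ref{basic}(c) and (d), each foot
$p$ of $x$ has a neighborhood in $M$ on which $c$ is defined and
continuous, and
\begin{equation}\label{trapped}
|c(p')|\le\rho\qquad\text{for all $p'$ near $p$.}
\end{equation}
We will reach a contradiction by examining the sign of $\ip{x}{N(p)}$.

\begin{lemma}\label{outward}
There is a foot $p$ of $x$ with $\ip{x}{N(p)}\le0$.
\end{lemma}

\begin{proof}
The points $y_j=(1+1/j)x$ lie in $W$ for large $j$. Let $p_j$ be a foot
of $y_j$. After passing to a subsequence, $p_j$ converges to a foot $p$
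of $x$. For large $j$ we have $c(p_j)=y_j+s_jN(p_j)$ with $s_j\ge0$. If
$\ip{x}{N(p)}>0$, then $\ip{y_j}{N(p_j)}>0$ for large $j$. This gives
$|c(p_j)|\ge|y_j|>\rho$, contradicting \eqref{trapped}.
\end{proof}

Fix such a foot $p$, and let $V$ be the kernel of $I-RS$ at $p$. By
Lemma~\ref{osculate}(b) and our hypothesis on $M$,
\begin{equation}\label{notumbilic}
V\ne T_pM.
\end{equation}

\begin{lemma}\label{tangent}
$\ip{x}{N(p)}<0$.
\end{lemma}

\begin{proof}
Suppose $\ip{x}{N(p)}=0$. Write $X=Y+uN$ with $Y$ tangent to $M$, and
let $\psi=\frac12|Y|^2$. At $p$ we have $Y=x$ and $u=-R$. The distance
from the origin to the normal line through $p'$ is $|Y(p')|$, and this
line contains $c(p')$. So $\psi$ has a local maximum at $p$, by
\eqref{trapped}.

From $\nabla_vY=v+uSv$ and $\nabla u=-SY$ we get
\begin{align*}
\nabla\psi&=(I+uS)Y,\\
\nabla^2\psi(v,v)&=|(I+uS)v|^2-\ip{SY}{v}^2+u\,\nabla S(v,v,Y).
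\end{align*}
The first equation shows that $x\in V$. Choose an orthonormal basis
$e_1,\ldots,e_n$ of $T_pM$ with $e_1=x/\rho$ and $Se_i=\kappa_ie_i$.
Since $\nabla S$ is trace free, at $p$ we have
$$\sum_{i\ge2}\nabla^2\psi(e_i,e_i)
=\sum_{i\ge2}(1-R\kappa_i)^2+R\rho\,\nabla S(e_1,e_1,e_1).$$
The last term vanishes by Lemma~\ref{osculate}(a), and the remaining sum
is positive by \eqref{notumbilic}. This is impossible at a local
maximum.
\end{proof}

\begin{lemma}\label{focal}
$V=\{0\}$.
\end{lemma}

\begin{proof}
Suppose not. Choose an orthonormal basis of $T_pM$ with
$Se_i=\kappa_ie_i$ and $\kappa_1=1/R$. Extend it by parallel transport
along the geodesics from $p$, and let $\xi_1,\ldots,\xi_n$ be the
corresponding normal coordinates. We write $S_{ij}=S(e_i,e_j)$, and
$S_{ijk}$ for the components of $\nabla S$ at $p$. The symbol $\sum'$
will denote a sum over the indices with $\kappa_i<\kappa_1$.

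Near $p$, define
$$a_i=\frac{S_{11i}}{\kappa_1-\kappa_i},\qquad
v=e_1+\xi_1\sum\nolimits'a_ie_i,\qquad
\kappa=\frac{S(v,v)}{|v|^2}.$$
Then $\kappa$ is smooth, and
$$\kappa=S_{11}+2\xi_1\sum\nolimits'a_iS_{1i}
-\xi_1^2\sum\nolimits'a_i^2(\kappa_1-\kappa_i)+O(|\xi|^3).$$
So at $p$ we have $\kappa=1/R$ and $\partial_i\kappa=S_{11i}$. By
\eqref{laplacians}, we also have
\begin{align*}
\Delta\kappa
&=H\kappa_1^2-|S|^2\kappa_1+4\sum\nolimits'a_iS_{11i}
-2\sum\nolimits'a_i^2(\kappa_1-\kappa_i)\\
&=H\kappa_1^2-|S|^2\kappa_1
+2\sum\nolimits'\frac{(\partial_i\kappa)^2}{\kappa_1-\kappa_i}.
\end{align*}

Put $s=1/\kappa$ and $G=X+sN$, so that $G(p)=x$. By
Lemma~\ref{basic}(a), $s\ge r$ near $p$. By Lemma~\ref{tangent},
$|p'+tN(p')|$ is decreasing in $t$ for $(p',t)$ near $(p,R)$. Since $r$
and $s$ are continuous and equal $R$ at $p$, we get
$|G|\le|c|\le\rho$ near $p$. Thus $|G|^2$ has a local maximum at $p$.

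All that follows is evaluated at $p$. Write $s_i=\partial_is$,
$x_i=\ip{x}{e_i}$ and $x_N=\ip{x}{N}$. We have
$dG(e_i)=(1-R\kappa_i)e_i+s_iN$, so the vanishing of $d|G|^2$ gives
\begin{equation}\label{critical}
(1-R\kappa_i)x_i+s_ix_N=0\qquad\text{for all }i.
\end{equation}
In particular, $s_i=0$ whenever $\kappa_i=\kappa_1$. Using
$\partial_i\kappa=-s_i/R^2$, we find
\begin{align*}
\Delta s&=-R^2\Delta\kappa+\frac2R|\nabla s|^2\\
&=-H+R|S|^2-2\sum\nolimits'\frac{\kappa_is_i^2}{1-R\kappa_i}.
\end{align*}
On the other hand, $\Delta G=(H+\Delta s-R|S|^2)N-2S\nabla s$ by
\eqref{laplacians}. Together with \eqref{critical}, this gives
$$\ip{x}{\Delta G}=x_N\Bigl(H+\Delta s-R|S|^2
+2\sum\nolimits'\frac{\kappa_is_i^2}{1-R\kappa_i}\Bigr)=0.$$
Therefore, by \eqref{notumbilic},
$$\tfrac12\Delta|G|^2=|dG|^2\ge\sum\nolimits'(1-R\kappa_i)^2>0,$$
which is impossible at a local maximum.
\end{proof}

It remains to exclude a ball with two points of contact.

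\begin{proof}[Proof of Theorem~\ref{maxprinciple}]
By Lemmas~\ref{focal} and \ref{basic}(b), $x$ has a foot $q\ne p$. Let
$\Pi$ be the hyperplane $\{y:\ip{y}{x}=\rho^2\}$, and let $\sigma$ be
the reflection in $\Pi$. By Lemma~\ref{tangent}, for $p'$ near $p$ the
normal line through $p'$ meets $\Pi$ in a single point
$$y(p')=p'+t(p')N(p'),$$
where $t$ is smooth, $t(p)=R$ and $y(p)=x$. At $p$ we have
$dy(v)=(I-RS)v+dt(v)N$. So $y$ is a diffeomorphism from a neighborhood
of $p$ onto a neighborhood of $x$ in $\Pi$.

By \eqref{trapped}, $\ip{c(p')}{x}\le\rho^2$. Since $\ip{N(p')}{x}<0$,
it follows that $t(p')\le r(p')$. In other words, the closed ball
$B(p')$ with center $y(p')$ and with $p'$ on its boundary lies in
$\overline W$, and its interior misses $M$.

In particular, the function $|y(p')-q|^2-|y(p')-p'|^2$ is nonnegative.
It vanishes at $p$, where its differential is $2\ip{dy}{p-q}$. Hence
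$p-q$ is perpendicular to $\Pi$. As $p$ and $q$ are distinct and
equidistant from $x\in\Pi$, we conclude that $q=\sigma(p)$.

Each ball $B(p')$ is invariant under $\sigma$, so
$\sigma(p')\in\overline W$. Thus the reflection of a neighborhood of $p$
in $M$ passes through $q$ and lies on one side of $M$. Its reflected
normal at $q$ is $(x-q)/R=N(q)$. By the tangency principle,
$\sigma(p')\in M$ for all $p'$ near $p$. Then $y(p')$ has the two
distinct feet $p'$ and $\sigma(p')$, and so $y(p')\in\Sigma$ by
Lemma~\ref{basic}(a).

We have shown that $\Sigma$ contains a neighborhood of $x$ in $\Pi$.
Since $|y|>\rho$ on $\Pi\setminus\{x\}$, this contradicts the choice of
$x$.
\end{proof}

\section{The case of arbitrary topology}\label{general}

We now prove Theorem~\ref{main}. To avoid any question about the
regularity of $\Sigma$, we enlarge it to a polyhedron inside $W$. Put
$m=n+1\ge3$.

\begin{proposition}\label{topology}
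Let $W\subset\R^m\setminus\{0\}$ be open, and let $\Sigma\subset W$ be
closed in $\R^m$. Suppose that $|x|$ has no local maximum on $\Sigma$.
Then there is a closed set $L$, with $\Sigma\subset L\subset W$, such
that $\R^m\setminus L$ has the homotopy type of a CW complex of
dimension at most $m-2$.
\end{proposition}

After a radial homeomorphism of $\R^m$ which takes spheres about the
origin to boundaries of cubes, we may replace $|x|$ in the hypothesis by
the piecewise linear function
$$F(x)=\max_i|x_i|.$$
Let $K$ be a locally finite linear triangulation of $\R^m$ whose
vertices are listed in a sequence. The \emph{upper link} of a vertex $v$
is the subcomplex of its link spanned by the vertices which come after
$v$. The argument below is an instance of discrete Morse theory (compare
\cite{BB,Fo}).

\begin{lemma}\label{ordering}
There are such a triangulation $K$, a listing of its vertices, and a
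subcomplex $L$ with $\Sigma\subset L\subset W$, so that
\begin{enumerate}
\item[(a)] every vertex of $L$ is joined to a later vertex by an edge of
$L$;
\item[(b)] the upper link of every vertex of $K$ is nonempty and
connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a polygonal arc \emph{ascending} if $F$ increases strictly along
it. Let $x\in\Sigma$, and let $\pi$ be the orthogonal projection onto
$x^\perp$. Near $x$, the function $F$ increases strictly in the
direction of the vector $x$. So $(\pi,F)$ is a piecewise linear chart
near $x$. Let $Q_x\subset W$ be an open neighborhood of $x$, of diameter
less than $1$, which is convex in this chart. By hypothesis there is
$y\in\Sigma\cap Q_x$ with $F(y)>F(x)$. The set
$$O_x=Q_x\cap\{F<F(y)\}$$
is an open neighborhood of $x$, and each of its points is joined to $y$
by an ascending arc in $Q_x$.

Choose a closed, locally finite polyhedron $P$ with
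$\Sigma\subset P\subset\bigcup_xO_x$, and triangulate it so that $F$ is
affine on each simplex. For each vertex $v$ of $P$, choose an ascending
arc $\alpha_v\subset W$ of diameter less than $1$ from $v$ to a point of
$\Sigma$. These arcs form a locally finite family. Set
$$L=P\cup\bigcup_v\alpha_v.$$
Let $K$ be a locally finite linear triangulation of $\R^m$ such that $F$
is affine on each simplex, and such that each simplex of $P$ and each
$\alpha_v$ is a subcomplex.

Call a vertex of $K$ in $L$ an \emph{exit} if an ascending edge of $L$
starts there. We claim that every vertex $w$ of $K$ in $L$ is joined to
an exit by a path of edges of $L$ on which $F$ is constant. If
$w\notin P$, then $w$ is an interior point of some $\alpha_v$, and is
itself an exit. Otherwise $w$ lies in a simplex $\tau$ of $P$. If
$F(w)<\max_\tau F$, then again $w$ is an exit. If not, $w$ lies in the
face of $\tau$ on which $F$ is largest. This face is a connected
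subcomplex of $K$ and contains a vertex $v$ of $P$, which is an exit
because of $\alpha_v$. This proves the claim.

List the vertices of $K$ in order of increasing $F$, which is possible
because $F$ is proper. Among the vertices of $L$ with the same value of
$F$, put first those which need more edges to reach an exit along a path
as in the claim. Break the remaining ties arbitrarily. Then (a) holds.

Let $v$ be any vertex of $K$. The set $\{F>F(v)\}$ is the complement of
a closed cube or of a point. So it meets every small ball about $v$ in a
nonempty connected set. Since $F$ is affine on simplices, it also meets
the link of $v$ in a nonempty connected set. That set deformation
retracts onto the subcomplex $A$ of the link spanned by the vertices
with $F>F(v)$. Thus $A$ is nonempty and connected.

Any other vertex $w$ of the upper link has $F(w)=F(v)$. The midpoint of
the edge $vw$ is not a local maximum of $F$ in $\R^m$. So some simplex
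containing $vw$ has a vertex $u$ with $F(u)>F(v)$, and the edge $wu$
joins $w$ to $A$ in the upper link. This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{topology}]
Take $K$, $L$ and the listing $v_1,v_2,\ldots$ from
Lemma~\ref{ordering}. For a simplex $\tau$ of $K$, let $\tau^*$ be its
dual cell. It has dimension $m-\dim\tau$, and its faces are the duals of
the simplices which contain $\tau$. The set $\R^m\setminus L$
deformation retracts onto the cell complex
$$D=\bigcup_{\tau\not\subset L}\tau^*.$$
Let $D_j$ be the union of the cells $\tau^*$ of $D$ for which $\tau$ has
a vertex among $v_1,\ldots,v_j$. These are finite subcomplexes which
exhaust $D$.

Fix $j$ and write $v=v_j$. The cells of $D_j$ which are not in $D_{j-1}$
and have dimension greater than $m-2$ are the following:
\begin{itemize}
\item the cell $v^*$, if $v\notin L$;
\item the cells $(vw)^*$, where $w$ is a vertex of the upper link of $v$
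and $vw\not\subset L$.
\end{itemize}
We will remove all of them by elementary collapses which leave $D_{j-1}$
untouched.

Say that a vertex $w$ of the upper link is \emph{cleared} if $(vw)^*$ is
not in the current complex. If $v\in L$, then $v^*$ is absent, and some
vertex is already cleared by Lemma~\ref{ordering}(a). If $v\notin L$,
choose any vertex $w$ of the upper link. Since $w^*$ is not in $D_j$,
the cell $(vw)^*$ is a free face of $v^*$, and we collapse this pair. In
both cases $v^*$ is now absent and some vertex is cleared.

Suppose that some vertex is not yet cleared. By Lemma~\ref{ordering}(b),
the upper link has an edge $ww'$ with $w$ cleared and $w'$ not cleared.
The cell $(vww')^*$ is a face of $(vw')^*$. The other dual cells which
contain it are
$$v^*,\quad (vw)^*,\quad w^*,\quad (w')^*,\quad (ww')^*.$$
The first two are absent, and the last three are not in $D_j$. So
$(vww')^*$ is a free face of $(vw')^*$, and collapsing this pair clears
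$w'$. After finitely many steps all vertices are cleared.

Hence $D_j$ collapses onto a complex obtained from $D_{j-1}$ by
attaching cells of dimension at most $m-2$. By induction and cellular
approximation, exactly as in \cite[Theorem 3.5]{Mi}, $D$ has the
homotopy type of a CW complex of dimension at most $m-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Place the origin in $E$. By Lemma~\ref{basic}(e) and
Theorem~\ref{maxprinciple}, Proposition~\ref{topology} applies to the
medial axis $\Sigma$ of $W$. Consider the maps
$$\overline E\hookrightarrow\R^{n+1}\setminus L
\hookrightarrow\R^{n+1}\setminus\Sigma\longrightarrow\overline E,$$
the last of which is the retraction of Lemma~\ref{basic}(e). Their
composition is the identity, so $\overline E$ is dominated by a complex
of dimension at most $n-1$. The same is true of its interior $E$.

Now let $n=2$. The homotopy groups of each component of $E$ inject into
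those of a graph. So the fundamental group is free and the higher
homotopy groups vanish. By Whitehead's theorem, the component has the
homotopy type of a graph. The last statement of the theorem follows by
taking for $W$ each side of $M$ in turn.
\end{proof}

\section{The finite topology case}\label{finitecase}

We will use the following consequence of classical results on
$3$-manifolds. A ball counts as a handlebody of genus zero.

\begin{lemma}\label{handlebody}
A compact connected $3$-manifold with boundary $Z\subset\R^3$, smooth up
to corners, which has the homotopy type of a graph is a handlebody.
\end{lemma}

\begin{proof}
A smooth sphere in the interior of $Z$ bounds a ball in $\R^3$, by
Alexander's theorem. Since $\pi_2(Z)=0$, the sphere has winding number
zero about every point outside $Z$. So the ball lies in $Z$, and $Z$ is
irreducible. A compact, orientable, irreducible $3$-manifold with
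nonempty boundary and free fundamental group is a handlebody
\cite[Chapter 5]{He}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
Let $W$ be the mean convex side of $M$. By \cite{KKS}, each end of $M$
converges exponentially, together with its tangent planes, to an end of
an embedded Delaunay surface, that is, a cylinder or an unduloid. Along
such an end, $X/|X|$ converges to the direction of the axis, while the
normal line stays a definite angle away from that direction. So $M$ is
transverse to $\partial B_R$ for all large $R$.

Fix such an $R$. Outside $B_R$, the pair $(\R^3,M)$ is diffeomorphic to
the product of $(\partial B_R,M\cap\partial B_R)$ with a half-line. Thus
$$E_R=\overline E\cap B_R\qquad\text{and}\qquad W_R=\overline W\cap B_R$$
are homotopy equivalent to $E$ and $W$. By Theorem~\ref{main} and
Lemma~\ref{handlebody}, both are handlebodies.

The set $M\cap\partial B_R$ consists of $k$ circles. For large $R$, each
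is close to a cross section of its Delaunay surface and bounds a disk in
$\partial B_R$ whose diameter is bounded independently of $R$. The
region $W$ lies immediately inside each circle, and $E$ lies immediately
outside. So no two of the disks are nested, and
$\overline W\cap\partial B_R$ is the union of these $k$ disjoint disks.

The closure of $S^3\setminus E_R$ is therefore obtained by gluing a ball
to $W_R$ along $k$ disjoint disks, and it is again a handlebody. This
shows that $\partial E_R$ is a Heegaard surface of $S^3$. It is the
union of $M\cap B_R$ and a sphere with $k$ holes, so
$$\chi(\partial E_R)=(2-2g-k)+(2-k)=2-2(g+k-1).$$
By \cite{Wa}, Heegaard surfaces of $S^3$ of the same genus are isotopic.
\end{proof}

\end{document}
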